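# THE LASSERRE INTEGRALITY RATIO OF $k$-SET PACKING

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We determine, up to lower-order terms in $k$, the integrality ratio of the Lasserre (Sum of Squares) system for $k$-Set Packing. For $1\le t\le k$ and arbitrary weights, the ratio at level $t$ is at most $(\frac14+O(t^{-1/73}))k$. Thus, for large $k$, a level that is polynomial in $1/\epsilon$ and independent of $k$ gives the ratio $(\frac14+\epsilon)k$. Conversely, there are unweighted instances whose ratio stays above $(\frac14-\epsilon)k$ up to a level linear in the number of sets. This lower bound needs no complexity assumption. Our rounding also gives a deterministic $(\frac14+\epsilon)k$-approximation algorithm that runs in time $n^{\mathrm{poly}(1/\epsilon)}$ when $k$ is part of the input, even for weighted independent sets in $(k+1)$-claw-free graphs.

## 1. INTRODUCTION

An instance of the weighted *$k$-Set Packing* problem consists of $n$ sets, each with at most $k$ elements and a positive weight. The goal is to select pairwise disjoint sets of maximum total weight. The *conflict graph* has a node for each set, and two nodes are adjacent if their sets intersect. No node of this graph has $k+1$ pairwise nonadjacent neighbors, that is, the graph is *$(k+1)$-claw-free*. Thus, $k$-Set Packing is a special case of the maximum-weight independent set problem in such graphs.

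The greedy algorithm has approximation guarantee $k$. For unit weights, Hurkens and Schrijver [12] obtained $\frac k2+\epsilon$, and Cygan [6] and Fürer and Yu [8] obtained $\frac{k+1}{3}+\epsilon$. For general weights, Berman [1] obtained $\frac{k+1}{2}+\epsilon$, and a series of improvements led to about $0.423k$ [22]. Recently, Hajiaghayi and Mittal [10] proved that the best guarantee for fixed $k$ is $(\frac14+o(1))k$ unless $\mathrm{NP}\subseteq\mathrm{BPP}$; see also [24]. Their hardness result follows earlier ones in [15, 16, 17]. Their algorithm takes time $F(k)\,\mathrm{poly}(n)$ with $F$ doubly exponential, and time $n^{F(k)}$ on claw-free graphs. They also give a randomized $(\frac14+\epsilon)k$-approximation for $k$-matchoids. It takes time $f(k,\epsilon)N^{g(\epsilon)}$ on inputs of length $N$, where $g$ is exponential in a power of $1/\epsilon$.

Less is known about convex relaxations. The standard LP has integrality ratio at most $k-1+\frac1k$ [7]. Chan and Lau [4] showed that a ratio of $k-2$ survives linearly many rounds of the Sherali-Adams system, whereas the Lovász theta function has ratio at most $\frac{k+1}2$ for unit weights. This left open the ratio of the higher levels of the Lasserre system. A claimed improvement to about $k/3$ was withdrawn [19], and Chalermsook, et al., [3] asked how the Lasserre system performs on claw-free graphs. The best upper bound that we know of comes from [10], where an LP is shown to have ratio $\frac k4+O(\sqrt k)$ for unit weights. That LP is implied by level $k^{O(\sqrt k)}$ of the Lasserre system. On the other side, NP-hardness gives only conditional lower bounds, and it says nothing about linear levels.

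We settle the question up to lower-order terms, from both sides.

- Level $\mathrm{poly}(1/\epsilon)$ has ratio at most $(\frac14+\epsilon)k$, for all $k\ge \mathrm{poly}(1/\epsilon)$ and all weights (Theorem 6.1).
- For large fixed $k$, level $\Omega(n)$ has ratio at least $(\frac14-\epsilon)k$, unconditionally and for unit weights (Theorem 8.1).

The first result comes with an algorithm whose running time does not depend on $k$. To our knowledge, the guarantee $(\frac14+\epsilon)k$ was not known to be achievable in time polynomial in both $n$ and $k$. Our results are asymptotic in $k$. They give nothing new for small $k$, and we do not claim the best lower-order terms for fixed $k$.

We use the Lasserre system through the decomposition theorem of Karlin, Mathieu and Nguyen [13]; see also [20]. If a set of nodes contains no independent set of size greater than $t$, then on this set a level-$t$ solution is a convex combination of integral solutions. We apply the theorem to a union of a few cliques, as Cheriyan and Gao [5] do for tree augmentation. This gives a random independent set of bounded size inside each neighborhood, which we call a *star*.

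The rounding uses a quadratic potential function of Motzkin-Straus type [18] with a penalty term. It alternates between improving the potential and committing to a small independent set. This scheme is the one of Hajiaghayi and Mittal [10]. They find the set to commit to by moving through the neighborhoods of larger and larger independent sets. Our main step replaces that search by the following assertion:

> if the potential cannot be improved by a small change, then a set that is cheap enough for the constant $\frac14$ can be found inside the neighborhood of a single node, and it has only $\mathrm{poly}(1/\epsilon)$ nodes; see Theorem 7.1.

The proof thins a star at a randomly chosen rate. It handles arbitrary weights directly.

For the lower bound, we construct binary constraint systems of degree $D$ that the Lasserre system regards as satisfiable, although only about a $2/D$ fraction of the constraints can be satisfied. We then encode each constraint by sets of about $2D$ elements.

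The paper is organized as follows. Section 2 fixes the notation. Section 3 introduces an LP based on stars, and Section 4 shows that the Lasserre system implies it. Section 5 defines the potential function, and Section 6 gives the algorithm and the upper bound. Section 7, the core of the upper bound, proves the assertion above. Sections 8 and 9 prove the lower bound.

## 2. PRELIMINARIES AND NOTATION

We collect here the notation for Sections 3–7.

**Graphs and neighborhoods.** Let $G=(V,E)$ be a graph with $n$ nodes and weights $w_v>0$. We write $u\sim v$ if $u=v$ or $uv\in E$. Let $N[v]=\{u:u\sim v\}$, and let $N[T]=\bigcup_{v\in T}N[v]$. A sum over $u\sim v$ in which both nodes vary runs over *ordered* pairs, including those with $u=v$.

**Vectors.** For $x\in\mathbb R^V$ and $J\subseteq V$, let $x(J)=\sum_{v\in J}x_v$ and $w\cdot x=\sum_v w_vx_v$. We put $b_v=\sqrt{w_v}$. The maximum weight of an independent set is denoted by $\mathrm{OPT}$. The *integrality ratio* of a relaxation is the supremum, over the instances under discussion, of its optimal value divided by $\mathrm{OPT}$.

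**Claws and cliques.** If $G$ is $(k+1)$-claw-free, then every independent subset of $N[c]$ has at most $k$ nodes, for each $c\in V$. Conflict graphs have a stronger property. We assume that the input sets are nonempty, and we classify the sets that meet $c$ by the first element of $c$ that they contain.

**Fact 2.1.** *In the conflict graph of an instance of $k$-Set Packing, each $N[c]$ can be partitioned into $k$ cliques, some of which may be empty.*

**Stars.** A *$t$-star at $c$* is an independent subset of $N[c]$ with at most $t$ nodes. It may be empty.

## 3. THE STAR LP RELAXATION

For an integer $t$ with $1\le t\le k$, the following LP has a variable $x_v$ for each node, and a variable $p_{c,T}$ for each node $c$ and each $t$-star $T$ at $c$.

$$
\begin{aligned}
(LP_t)\quad\text{maximize}:\ & w\cdot x\\
\text{subject to}:\ & x(N[c])\le k, &&\forall c\in V\\
&\textstyle\sum_T p_{c,T}=1, &&\forall c\in V\\
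&\textstyle\sum_{T\ni a}p_{c,T}\ge \frac tk\,x_a, &&\forall c\in V,\ a\in N[c]\\
&x,p\ge0
\end{aligned}
$$

Its size is $n^{O(t)}$, whatever the value of $k$. We call $x$ *feasible* if a suitable $p$ exists.

**Lemma 3.1.** *Let $G$ be $(k+1)$-claw-free. Suppose that for each $c$ there is a random independent set $I_c\subseteq N[c]$ with $\Pr[a\in I_c]=x_a$ for all $a\in N[c]$. Then $x$ is feasible for $(LP_t)$. In particular, the optimal value of $(LP_t)$ is at least $\mathrm{OPT}$.*

*Proof.* Since $|I_c|\le k$, we have $x(N[c])\le k$. Choose a uniformly random subset of $I_c$ of size $\min\{t,|I_c|\}$. It is a $t$-star, and it keeps each node of $I_c$ with probability at least $t/k$. For the last statement, take $x$ to be the incidence vector of an optimal solution. □

## 4. THE LASSERRE SYSTEM AND ITS LOCAL DISTRIBUTIONS

We use the usual form of the Lasserre system for independent sets; see [14]. A solution of $\mathrm{LAS}_t(G)$ is a vector $y$, indexed by the subsets of $V$ of size at most $2t$, such that

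$$y_\emptyset=1,\qquad y_I=0\ \text{ if $I$ is not independent},\qquad (y_{I\cup I'})_{|I|,|I'|\le t}\succeq0 .$$

Its *projection* is the vector $x$ with $x_v=y_{\{v\}}$, and its value is $w\cdot x$. The next lemma is the case of the decomposition theorem [13, 20] that we need. We include its short proof.

**Lemma 4.1.** *Let $y\in\mathrm{LAS}_t(G)$, and suppose that every independent subset of $J\subseteq V$ has at most $t$ nodes. Then there is a random independent set $T\subseteq J$ with $\Pr[v\in T]=y_{\{v\}}$ for all $v\in J$.*

*Proof.* Consider the real functions on the independent subsets $T$ of $J$. The functions $\chi_I(T)=\mathbf 1[I\subseteq T]$, for independent $I\subseteq J$, form a basis. Define a linear functional by $L(\chi_I)=y_I$.

The product $\chi_I\chi_{I'}$ equals $\chi_{I\cup I'}$ if $I\cup I'$ is independent, and it is zero otherwise. Hence $L(\chi_I\chi_{I'})=y_{I\cup I'}$, and so $L(f^2)\ge0$ for every $f$. The indicator $\mathbf 1_T$ of a single set $T$ is its own square, so $L(\mathbf 1_T)\ge0$. These numbers sum to $y_\emptyset=1$, and their sum over $T\ni v$ is $y_{\{v\}}$. □

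**Lemma 4.2.** *Let $1\le t\le k$.*

(1) *If $G$ is the conflict graph of an instance of $k$-Set Packing, then the projection of each $y\in\mathrm{LAS}_t(G)$ is feasible for $(LP_t)$.*

(2) *If $G$ is $(k+1)$-claw-free, then the projection of each $y\in\mathrm{LAS}_k(G)$ is feasible for $(LP_t)$.*

*Proof.* **(1):** Partition $N[c]$ into $k$ cliques by Fact 2.1. By Lemma 4.1, each clique has $x$-value at most one, so $x(N[c])\le k$. Choose $t$ of the cliques uniformly at random, and apply Lemma 4.1 to their union. The result is a random $t$-star that contains each $a\in N[c]$ with probability $\frac tk x_a$.

**(2):** Apply Lemma 4.1 to each $N[c]$, and then apply Lemma 3.1. □

**Remark 4.3.** *Our bounds also hold for the Lasserre tightenings of the standard LP and of the clique LP, up to a constant shift of the level. In those tightenings, $y_{\{u,v\}}=0$ for adjacent $u,v$, and positive semidefiniteness extends this to all sets that are not independent. Conversely, the slack $h=1-\sum_{v\in C}x_v$ of a clique $C$ satisfies $h^2=h$ on independent sets. Thus $hf^2=(hf)^2$, and a solution of $\mathrm{LAS}_{t+1}(G)$ satisfies the level-$t$ constraint for $C$.*

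## 5. POTENTIAL FUNCTION

In Sections 5–7, we fix a feasible solution $x$ of $(LP_t)$, and we put
$$\nu=x/k,\qquad \delta=2t^{-1/73}.$$
We assume that $\delta\le\frac14$; the other case is handled at the start of the proof of Theorem 6.1. The constraints of $(LP_t)$ give $\nu(N[v])\le1$ and $\nu_v\le1/t\le\delta/2$ for each node $v$.

A *state* is a vector $z\in\mathbb Z_{\ge0}^V$ such that $z_v=0$ whenever $\nu_v=0$. Let $U$ denote its support. We define
$$\mu_v=b_v\nu_vz_v,\qquad d_v=\mu(N[v]),\qquad Q(K)=\sum_{u,v\in K,\ u\sim v}\mu_u\mu_v\quad(K\subseteq V).$$
The potential function is
$$\Phi(z)=2\sum_v w_v\nu_v\,h(z_v)-Q(V),\qquad\text{where } h(j)=\sum_{i=1}^{j}\big(1-\delta\, i^{1/7}\big).$$
Observe that $\Phi(0)=0$ and $h(j)\le\delta^{-7}$. The exponent $\frac17$ is chosen to produce the coefficient $\frac14$ in Lemma 5.3 below.

**Lemma 5.1.** *If $z_v=1$ for all $v\in U$, then $\Phi(z)\ge(1-2\delta)\sum_{v\in U}w_v\nu_v$.*

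*Proof.* Since $b_ub_v\le\frac12(w_u+w_v)$, we have $Q(V)\le\sum_{v\in U}w_v\nu_v\,\nu(N[v])\le\sum_{v\in U}w_v\nu_v$. Moreover, $h(1)=1-\delta$. □

For $v\in U$, let
$$\tau_v=1-\frac{d_v}{b_v}-\delta z_v^{1/7}.$$
We call the state *stable* if $-\delta/2\le\tau_v\le2\delta$ for all $v\in U$. An *adjustment* at $v\in U$ increases $z_v$ by one if $\tau_v>2\delta$, and decreases $z_v$ by one if $\tau_v<-\delta/2$.

**Lemma 5.2.** *An adjustment at $v$ increases $\Phi$ by at least $\frac12\delta w_v\nu_v$.*

*Proof.* Changing $z_v$ by $\pm1$ changes $Q(V)$ by $\pm2b_v\nu_vd_v+w_v\nu_v^2$. Hence, a decrease changes $\Phi$ by $w_v\nu_v(-2\tau_v-\nu_v)$. Since $(z_v+1)^{1/7}\le z_v^{1/7}+1$, an increase changes $\Phi$ by at least $w_v\nu_v(2\tau_v-2\delta-\nu_v)$. Now use $\nu_v\le\delta/2$. □

For $T\subseteq U$, we define
$$\mathrm{cost}(T)=Q(N[T])+\sum_{u\in N[T]\cap U}\mu_u\Big(\frac{b_u-d_u}{4}+4\delta b_u\Big).$$

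**Lemma 5.3.** *Suppose that the state is stable. Then:*

(1) *For each $v\in U$, we have $d_v\le b_v$ and $z_v\le(2/\delta)^7$.*

(2) *For each $T\subseteq U$, setting $z$ to zero on $N[T]$ decreases $\Phi$ by at most $\mathrm{cost}(T)$.*

*Proof.* Let $\sigma_v=1-d_v/b_v=\tau_v+\delta z_v^{1/7}$.

**(1):** Since $z_v\ge1$ and $\tau_v\ge-\delta/2$, we have $1\ge\sigma_v\ge\frac12\delta z_v^{1/7}>0$. Both statements follow.

**(2):** Let $K=N[T]\cap U$. The decrease equals
$$Q(K)+2\sum_{u\in K}\big(w_u\nu_uh(z_u)-\mu_ud_u\big).$$
Comparison with an integral gives $h(j)\le j(1-\frac78\delta j^{1/7})$. Also, $w_u\nu_uz_u=b_u\mu_u$ and $\delta z_u^{1/7}\ge\sigma_u-2\delta$. Therefore,
$$2\big(w_u\nu_uh(z_u)-\mu_ud_u\big)\le2b_u\mu_u\Big(\sigma_u-\frac78(\sigma_u-2\delta)\Big)=\mu_u\Big(\frac{b_u-d_u}4+\frac72\delta b_u\Big).\qquad\square$$

## 6. ALGORITHM AND CREDITS

Our upper bound is the following.

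**Theorem 6.1.** *There is an absolute constant $C$ such that the following hold for all $1\le t\le k$ and all weights, with $\rho=(\frac14+Ct^{-1/73})k$.*

(1) *The integrality ratio of $(LP_t)$ on $(k+1)$-claw-free graphs is at most $\rho$.*

(2) *The integrality ratio of $\mathrm{LAS}_t$ for $k$-Set Packing is at most $\rho$. The integrality ratio of $\mathrm{LAS}_k$ on $(k+1)$-claw-free graphs is at most $\frac k4+Ck^{72/73}$.*

(3) *There is a deterministic $\rho$-approximation algorithm for maximum-weight independent set in $(k+1)$-claw-free graphs that runs in time $n^{O(t)}$ times a polynomial in the input length.*

The potential of the starting state serves as the credit of the algorithm. Adjustments add to the credit. Committing to an independent set $T$ uses up at most $\mathrm{cost}(T)$ of it.

> **Algorithm 1:** Round a feasible solution $x$ of $(LP_t)$.
>
> 1. Let $A:=\emptyset$. Let $z_v:=1$ if $w_v\nu_v\ge\delta(w\cdot\nu)/n$, and $z_v:=0$ otherwise.
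> 2. Apply adjustments until the state is stable.
> 3. If $U=\emptyset$, then return $A$.
> 4. Among the nonempty $t$-stars $T\subseteq U$, find one that minimizes $\mathrm{cost}(T)/w(T)$.
> 5. Add $T$ to $A$, set $z$ to zero on $N[T]$, and go to Step 2.

A node never returns to $U$ after leaving it, so $A$ is always independent. Theorem 7.1, proved in the next section, shows that the set chosen in Step 4 satisfies $\mathrm{cost}(T)\le\theta\,w(T)$, where $\theta=\frac14+7\delta$.

*Proof of Theorem 6.1.* We may assume that $w\cdot x>0$. First, suppose that $\delta>\frac14$. Scan the nodes by decreasing weight and pick an independent set $A$ greedily. Every node lies in $N[a]$ for some $a\in A$ of at least the same weight. Hence $w\cdot x\le k\,w(A)$, which suffices if $C\ge8$.

Now let $\delta\le\frac14$, and run Algorithm 1. The nodes omitted in Step 1 contribute at most $\delta(w\cdot\nu)$ to $w\cdot\nu$. By Lemma 5.1, the starting potential satisfies $\Phi_0\ge(1-2\delta)(1-\delta)\,w\cdot\nu$. Let $\Gamma$ denote the total gain from the adjustments made so far. By Lemma 5.3 and Theorem 7.1, at all times
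$$\Phi_0+\Gamma-\theta\,w(A)\ \le\ \Phi\ \le\ 2\delta^{-7}\,w\cdot\nu. \tag{6.1}$$
Each adjustment gains at least $\delta^2(w\cdot\nu)/(2n)$ by Lemma 5.2, and Step 5 is executed at most $n$ times. Thus the algorithm terminates. At termination $\Phi=0$, so
$$w(A)\ge\frac{\Phi_0}{\theta}\ge\frac{(1-2\delta)(1-\delta)}{\frac14+7\delta}\cdot\frac{w\cdot x}{k}.$$
This proves (1). Statement (2) follows by Lemma 4.2.

For (3), we may assume that $t\le n$, since otherwise exhaustive search applies, and then that $k\le n$. Solve $(LP_t)$ and round an optimal solution. By Lemma 3.1, we have $w(A)\le\mathrm{OPT}\le k(w\cdot\nu)$. Hence (6.1) bounds the number of adjustments by $O(n(k+\delta^{-7})/\delta^2)$. Step 4 examines $n^{O(t)}$ sets. □

**Remark 6.2.** *The algorithm does not need exact roots. It suffices to evaluate $\tau_v$ and $\mathrm{cost}(T)/w(T)$ to within $\delta/10$. This changes only the absolute constants above.*

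## 7. ANALYSIS: A CHEAP STAR ALWAYS EXISTS

This section completes the upper bound by proving the following result.

**Theorem 7.1.** *Suppose that the state is stable and $U\neq\emptyset$. Then there is a nonempty $t$-star $T\subseteq U$ with $\mathrm{cost}(T)\le(\frac14+7\delta)\,w(T)$.*

Throughout the section, all nodes and neighborhoods are taken in $G[U]$. For $a\sim u$, let
$$g_{au}=\mu(N[a]\cap N[u]).$$

Informally, consider a node $a$ of a star at $c$, and a neighbor $u$ of $a$. The node $a$ is charged $g_{au}$ for deleting $u$, unless $u$ is adjacent to $c$, in which case the whole star shares the charge. For a random center $c\in N[a]$, the charge is shared with probability $g_{au}/d_a$. The expected charge is therefore $g_{au}(1-g_{au}/d_a)\le d_a/4$. The difficulty is that neighbors of *different* nodes of the star may be adjacent, which adds to $Q$. We control these pairs by thinning the star at a random rate.

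### 7.1. A random scale.

Let $S=\delta^{-65}$ and $\kappa=\frac1{65}$. Let $s$ be a random number in $[1,S]$ with density $\kappa s^{\kappa-1}/(\delta^{-1}-1)$. For $j\ge1$, put $P(j)=\Pr[s\le j]$. Thus $P(j)=(j^\kappa-1)/(\delta^{-1}-1)$ for $j\le S$. Let $\psi(\xi)=\min\{\xi,1/\xi\}$.

**Lemma 7.2.** *For every $j\ge1$, we have $\mathbb E\,\psi(j/s)\le\frac1{32}\big(P(j)+2\delta\big)$.*

*Proof.* For $j>S$, we have $\psi(j/s)\le\psi(S/s)$ and $P(j)=P(S)$. So we may assume that $j\le S$. We have
$$\int_0^\infty\psi(j/s)\,\kappa s^{\kappa-1}\,ds=\kappa j^\kappa\Big(\frac1{1+\kappa}+\frac1{1-\kappa}\Big)=\frac{130}{4224}\,j^\kappa\le\frac{j^\kappa}{32}.$$
Finally, $j^\kappa/(\delta^{-1}-1)=P(j)+1/(\delta^{-1}-1)\le P(j)+2\delta$. □

### 7.2. Thinning one star.

Given an independent set $T$, we obtain its *thinning* $T'$ by drawing $s$ and then keeping each node of $T$ independently with probability $1/s$.

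**Lemma 7.3.** *Let $c\in U$, and let $T\subseteq N[c]$ be independent. Then*
$$\mathbb E\big[s\,Q(N[T'])\big]\le 2S\sum_{u\sim c}\mu_ud_u+\sum_{a\in T}\ \sum_{u\sim a,\ u\not\sim c}\mu_u\Big(\max\Big\{g_{au},\frac{d_u}{16}\Big\}+\delta d_u\Big).$$

*Proof.* First, fix $s$. Let $j_u=|T\cap N[u]|$ and $f_u=\min\{1,j_u/s\}$.

Suppose that $u,v\in N[T']$. Then either some node of $T'$ lies in $N[u]\cap N[v]$, or $T'$ has two distinct nodes, one in $N[u]$ and one in $N[v]$. The second event has probability at most $\min\{1,\,j_u/s,\,j_v/s,\,j_uj_v/s^2\}=f_uf_v$. Hence
$$\Pr\big[u,v\in N[T']\big]\le\frac{|T\cap N[u]\cap N[v]|}{s}+f_uf_v. \tag{7.1}$$

Call $u$ *ordinary* if $u\not\sim c$ and $j_u<s$. For an ordered pair $u\sim v$, we use (7.1) if $u$ is ordinary, and we use the bound one otherwise. Since $f_uf_v\le\frac12(f_u^2+f_v^2)$, we have $\sum_{u\sim v}\mu_u\mu_vf_uf_v\le\sum_u\mu_ud_uf_u^2$. Moreover, $f_u=1$ whenever $j_u\ge s$. It follows that
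$$\mathbb E\big[Q(N[T'])\,\big|\,s\big]\le2\sum_{u\sim c}\mu_ud_u+2\sum_{u\not\sim c}\mu_ud_uf_u^2+\frac1s\sum_{u\text{ ordinary}}\mu_u\sum_{a\in T\cap N[u]}g_{au}.$$

If $j_u\ge1$, then $sf_u^2=j_u\psi(j_u/s)$. Multiplying by $s\le S$, we get
$$s\,\mathbb E\big[Q(N[T'])\,\big|\,s\big]\le2S\sum_{u\sim c}\mu_ud_u+\sum_{a\in T}\ \sum_{u\sim a,\ u\not\sim c}\mu_u\Big(2d_u\psi(j_u/s)+g_{au}\mathbf 1[s>j_u]\Big).$$
Now average over $s$. By Lemma 7.2, the expression in parentheses has expectation at most
$$\frac{d_u}{16}P(j_u)+g_{au}\big(1-P(j_u)\big)+\frac{\delta d_u}{8}\ \le\ \max\Big\{g_{au},\frac{d_u}{16}\Big\}+\delta d_u.\qquad\square$$

### 7.3. Averaging over the stars.

For $a\sim u$, define
$$X(a,u)=\Big(1-\frac{g_{au}}{d_a}\Big)\max\Big\{g_{au},\frac{d_u}{16}\Big\}.$$

**Lemma 7.4.** *For all $a\sim u$, we have $X(a,u)+X(u,a)\le\frac14(d_a+d_u)$.*

*Proof.* We may assume that $d_a\le d_u$. Note that $0\le g_{au}=g_{ua}\le d_a$. Since $g(1-g/d)\le d/4$ for all $g$, we have
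$$X(a,u)\le\max\{d_a/4,\ d_u/16\},\qquad X(u,a)\le\max\{d_u/4,\ d_a/16\}=d_u/4.$$

**Case 1:** $d_u\le4d_a$. Then $X(a,u)\le d_a/4$, and we are done.

**Case 2:** $d_u>4d_a$. Then $X(a,u)\le d_u/16$. Also, $X(u,a)\le\max\{g_{au},d_a/16\}\le d_a\le\frac14d_a+\frac3{16}d_u$. Adding the two bounds gives the result. □

*Proof of Theorem 7.1.* Let $m=S/\delta=\delta^{-66}$. By Lemma 5.3(1), each $a\in U$ satisfies
$$m\mu_a/b_a=m\,z_a\nu_a\le2^7\delta^{-73}\nu_a\le t\nu_a.$$
For each $c\in U$, the solution of $(LP_t)$ gives a random $t$-star at $c$ that contains each $a\in N[c]$ with probability at least $t\nu_a$. By discarding nodes with suitable probabilities, we obtain a random $t$-star $T_c\subseteq U$ such that
$$\Pr[a\in T_c]=m\mu_a/b_a\qquad\forall a\in N[c]. \tag{7.2}$$
Let $T'_c$ be its thinning, with $s$ drawn independently of $T_c$. For a function $f$ on sets of nodes, put
$$\langle f\rangle=\sum_{c\in U}\frac{\mu_c}{m}\,\mathbb E\big[s\,f(T'_c)\big].$$
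Let $Y=\sum_v\mu_vd_v^2$ and $Z=\sum_v\mu_vd_vb_v$. By Lemma 5.3(1), we have $0<Y\le Z$. We estimate the weight and the two parts of the cost.

**The weight.** By (7.2), we have $\langle w\rangle=\sum_{a\sim c}\mu_c(\mu_a/b_a)w_a=Z$.

**The quadratic part.** For $a\sim u$, (7.2) and $d_a\le b_a$ give
$$\sum_{c\not\sim u}\frac{\mu_c}{m}\Pr[a\in T_c]=\frac{\mu_a}{b_a}(d_a-g_{au})\le\mu_a\Big(1-\frac{g_{au}}{d_a}\Big).$$
Hence, by Lemmas 7.3 and 7.4,
$$\big\langle Q(N[\cdot])\big\rangle\le\frac{2S}{m}\,Y+\sum_{a\sim u}\mu_a\mu_u\big(X(a,u)+\delta d_u\big)\le\Big(2\delta+\frac14+\delta\Big)Y.$$

**The linear part.** Given $s$ and $T_c$, the node $u$ lies in $N[T'_c]$ with probability at most $|T_c\cap N[u]|/s$. Thus
$$\big\langle\mathbf 1[u\in N[\cdot]]\big\rangle\le\sum_{a\in N[u]}\frac{\mu_ad_a}{b_a}\le d_u.$$
The coefficients in the linear part of the cost are nonnegative. So this part contributes at most
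$$\sum_u\mu_ud_u\Big(\frac{b_u-d_u}{4}+4\delta b_u\Big)=\frac{Z-Y}{4}+4\delta Z.$$

Adding the two parts, we get $\langle\mathrm{cost}\rangle\le(\frac14+7\delta)Z=(\frac14+7\delta)\langle w\rangle$. The empty set contributes zero to both sides, and $Z>0$. Therefore some nonempty outcome of some $T'_c$ satisfies the theorem. □

## 8. LOWER BOUND I: A SPARSE SYSTEM OF CONSTRAINTS

We turn to the lower bound. The notation of Sections 5–7 is no longer in use.

**Theorem 8.1.** *For every $\epsilon>0$ and every sufficiently large $k$, there is $\gamma>0$ with the following property. For infinitely many $n$, there is an unweighted instance of $k$-Set Packing with $n$ sets on which level $\lfloor\gamma n\rfloor$ of the Lasserre system has value at least $(\frac14-\epsilon)k\cdot\mathrm{OPT}$.*

This section constructs a system of binary constraints, and Section 9 encodes it by sets. A *labeling* assigns a label from an alphabet $\Sigma$ to each vertex of a graph. Let $\mathcal F_j$ denote the span of the real functions of the labeling that depend on at most $j$ vertices.

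**Proposition 8.2.** *Let $r\ge3$ and $D\ge4$ be integers. There are $\beta>0$ and an alphabet $\Sigma$ of size at most $D^{2r^2}$ with the following property. For every large even $N$, there is a simple $D$-regular graph $H$ on $N$ vertices, with a constraint on each edge, such that:*

(1) *Every labeling satisfies fewer than $\frac{r}{r-2}N$ constraints.*

(2) *For each integer $t$ with $1\le t\le\beta N/(40r)$, there is a linear functional $\widetilde{\mathbb E}$ on $\mathcal F_{4t}$ such that $\widetilde{\mathbb E}[1]=1$, $\widetilde{\mathbb E}[f^2]\ge0$ for all $f\in\mathcal F_{2t}$, and $\widetilde{\mathbb E}\big[\mathbf 1[e\text{ is satisfied}]\big]=1$ for every edge $e$.*

The union bound for (1) is similar to the one in the sparsification argument of Lee and Manurangsi [15]. The functional in (2) follows the method of Grigoriev [9] and Schoenebeck [21]. The point of the construction is that the expansion required by this method holds for *binary* constraints that leave only one degree of freedom out of $r$.

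### 8.1. The construction.

We use two known facts about a random $D$-regular graph on $N$ vertices. For every $\eta>0$ there is $\beta_0>0$ such that, with probability $1-o(1)$, every set $W$ of at most $\beta_0N$ vertices spans at most $(1+\eta)|W|$ edges [11, Theorem 4.16]. Moreover, the girth is at least $r$ with probability bounded away from zero [2].

Let $H$ have both properties with $\eta=1/(6r)$, and let $\beta=\beta_0/2$. For an edge set $F$, let $V(F)$ be the set of its ends. Then
$$|F|-|V(F)|\le\frac{|F|}{6r}\qquad\text{whenever }|F|\le\beta N. \tag{8.1}$$

Let $q$ be a power of two with $2D^r\le q<4D^r$, and let $\Sigma=\mathbb F_q^r$. Thus $|\Sigma|\le D^{2r^2}$. An edge lies on a common trail of $r$ edges with fewer than $2D^r$ other edges. So we can greedily choose $\alpha_e\in\mathbb F_q$, for each edge $e$, such that the edges of every trail of $r$ edges receive distinct values. Put $a_e=(1,\alpha_e,\dots,\alpha_e^{r-1})$. The vectors $a_e$ along such a trail form a basis of $\mathbb F_q^r$.

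Given vectors $c_e\in\mathbb F_q^r$, the constraint of the edge $e=uv$ on the labels $X_u,X_v$ is
$$X_u+X_v+c_e\in\mathbb F_q\,a_e .$$

*Proof of Proposition 8.2(1).* Choose the vectors $c_e$ independently and uniformly. A fixed labeling satisfies each constraint independently with probability $q^{1-r}$. Let $M=\lceil rN/(r-2)\rceil$. Since $M\ge N$, we have $\binom{DN/2}{M}\le(3D/2)^M<q^M$. Thus, the probability that some labeling satisfies $M$ constraints is less than
$$q^{rN}\cdot q^{M}\cdot q^{(1-r)M}=q^{rN-(r-2)M}\le1 .$$
We fix vectors $c_e$ for which no such labeling exists. □

### 8.2. Flows and their boundaries.

A *flow* $\lambda$ assigns to each edge $e$ a vector $\lambda_e\in\mathbb F_q^r$ with $\langle\lambda_e,a_e\rangle=0$. Its *boundary* $\partial\lambda$ assigns to each vertex $v$ the vector $\sum_{e\ni v}\lambda_e$. We write $|\lambda|$ and $|\partial\lambda|$ for the sizes of their supports.

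**Lemma 8.3.** *If $|\lambda|\le\beta N$, then $|\lambda|\le5r\,|\partial\lambda|$.*

*Proof.* Let $F$ be the support of $\lambda$, and let $B$ be the support of $\partial\lambda$. Degrees refer to $F$. Call a vertex of $V(F)$ *special* if it is in $B$ or has degree at least three. Every vertex of degree one is in $B$. Thus, a vertex that is not special has degree two, and $\lambda$ takes the same value on its two edges.

No trail of $r$ edges of $F$ has all its internal vertices nonspecial. Indeed, on such a trail $\lambda$ would be a constant nonzero vector that is orthogonal to a basis. Since the girth is at least $r$, it follows that every cycle of $F$ has a special vertex. Hence $F$ splits into trails that have special ends, nonspecial internal vertices, and fewer than $r$ edges each. The number of these trails is half the sum of the degrees of the special vertices.

By (8.1), we have $\sum_{v\in V(F)}(\deg v-2)\le|F|/(3r)$. So the sum of $\deg v-2$ over the vertices of degree at least three is at most $|F|/(3r)+|B|$. The sum of their degrees is at most three times this bound. The other special vertices lie in $B$ and have degree at most two. Therefore,
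$$|F|\le\frac r2\Big(\frac{|F|}{r}+3|B|+2|B|\Big),$$
which gives $|F|\le5r|B|$. □

*Proof of Proposition 8.2(2).* Let $\mathrm{Tr}$ be the trace from $\mathbb F_q$ to $\mathbb F_2$. For $\xi\in(\mathbb F_q^r)^{V(H)}$ and a flow $\lambda$, put
$$\chi_\xi(X)=(-1)^{\mathrm{Tr}\sum_v\langle\xi_v,X_v\rangle},\qquad \mathrm{sg}(\lambda)=(-1)^{\mathrm{Tr}\sum_e\langle\lambda_e,c_e\rangle}.$$
The functions $\chi_\xi$ with $|\xi|\le j$ form a basis of $\mathcal F_j$.

Call a flow *short* if $|\lambda|\le20rt$. The sum of two short flows has support of size at most $\beta N$. By Lemma 8.3, this sum is short if its boundary has support of size at most $4t$, and it is zero if its boundary is zero. In particular, a short flow is determined by its boundary. For $|\xi|\le4t$, define
$$\widetilde{\mathbb E}[\chi_\xi]=\begin{cases}\mathrm{sg}(\lambda)&\text{if }\xi=\partial\lambda\text{ for a short flow }\lambda,\\0&\text{otherwise.}\end{cases}$$
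The zero flow gives $\widetilde{\mathbb E}[1]=1$.

Call $\xi,\xi'$ with $|\xi|,|\xi'|\le2t$ *equivalent* if $\xi+\xi'$ is the boundary of a short flow. By the previous paragraph, this is an equivalence relation. In each class, fix a member $\xi_0$, and let $\lambda^\xi$ be the short flow with boundary $\xi+\xi_0$. Then $\widetilde{\mathbb E}[\chi_\xi\chi_{\xi'}]=\mathrm{sg}(\lambda^\xi)\,\mathrm{sg}(\lambda^{\xi'})$ within a class, and it is zero between different classes. Hence, for $f=\sum_\xi f_\xi\chi_\xi\in\mathcal F_{2t}$,
$$\widetilde{\mathbb E}[f^2]=\sum_{\text{classes }\mathcal C}\Big(\sum_{\xi\in\mathcal C}f_\xi\,\mathrm{sg}(\lambda^\xi)\Big)^2\ge0 .$$

Finally, the indicator of the constraint of $e$ is the average of $\mathrm{sg}(\lambda)\chi_{\partial\lambda}$ over the flows $\lambda$ that vanish outside $e$. These flows are short, so $\widetilde{\mathbb E}$ maps each term to one. □

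## 9. LOWER BOUND II: ENCODING THE LABELS BY SETS

An *$(h,R,L)$-gadget* is a family of sets $\Gamma(i,X)$, for $h$ *indices* $i$ and $R$ *labels* $X$, such that:

(i) each set has at most $L$ elements;

(ii) $\Gamma(i,X)\cap\Gamma(j,X)=\emptyset$ whenever $i\ne j$;

(iii) $\Gamma(i,X)\cap\Gamma(j,Y)\neq\emptyset$ for all $i,j$ whenever $X\ne Y$.

These families are closely related to covering arrays of strength two. We need $L=(1+o(1))h$ when $R$ is a large power of $h$. An encoding with this effect is also the basis of the hardness result in [10]. For completeness, we give a construction by repeated squaring of the number of labels.

### 9.1. Gadgets.

**Fact 9.1.** *If $g$ is a prime power and $\rho\ge1$ is an integer, then there is a $(g,g^\rho,\rho g)$-gadget.*

*Proof.* For $i\in\mathbb F_g$ and $X\in\mathbb F_g^\rho$, take $\Gamma(i,X)=\{(l,y,X_ly+i):1\le l\le\rho,\ y\in\mathbb F_g\}$. Distinct parallel lines are disjoint, and lines of different slopes meet. □

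**Lemma 9.2.** *Let $a$ be a prime, let $g\ge a$ be a power of $a$, and let $h=ag$ and $R=a^{2\rho}$. If there is an $(h,R,L)$-gadget, then there is an $(ah,\,R^2,\,aL+16\rho^2h)$-gadget.*

*Proof.* View $K=\mathbb F_{a^2}$ as a plane over $\mathbb F_a$. Its $a^2$ nonvertical lines form $a$ parallel classes of $a$ lines each, and every point lies on $a$ of them.

The new indices are the pairs $(\ell,i)$, where $\ell$ is a nonvertical line and $1\le i\le g$. The new labels are the maps $X(p)=Ap+B$ from $K$ to $K^\rho$, where $A,B\in K^\rho$. There are $ah$ indices and $R^2\le g^{4\rho}$ labels. The set of $(\ell,i)$ and $X$ is a union of sets from smaller gadgets on disjoint ground sets. These gadgets are of three kinds.

**Points.** For each $p\in K$, take a copy of the given gadget, with label set $K^\rho$. Its indices are the $h$ pairs $(\ell,i)$ with $p\in\ell$. The pair $(\ell,i)$ with label $X$ uses its set with label $X(p)$. These copies contribute at most $aL$ elements.

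**Parallel classes.** For each class, take an $(h,R^2,4\rho h)$-gadget from Fact 9.1. Its indices are the pairs whose line is in the class, and it is used with label $X$. This contributes at most $4\rho h$ elements.

**Collisions.** Fix three $\mathbb F_a$-linear maps $\phi_1,\phi_2,\phi_3:K\to\mathbb F_a$ that are pairwise linearly independent. For each $l\le\rho$, each $j\le3$, and each $\mathbb F_a$-affine map $\vartheta:K\to\mathbb F_a$, take a $(g,R^2,4\rho g)$-gadget from Fact 9.1. The pair $(\ell,i)$ with label $X$ uses the set with index $i$ and label $X$ of this gadget if and only if the zero set of
$$p\mapsto\phi_j(X(p)_l)-\vartheta(p)$$
is exactly $\ell$. Given $\ell,X,l,j$, this happens for $a-1$ maps $\vartheta$. These gadgets contribute at most $3\rho(a-1)\cdot4\rho g\le12\rho^2h$ elements.

This proves (i). Property (ii) holds within each of the smaller gadgets. For the third kind, note that a given label $X$ allows at most one line to use the gadget.

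For (iii), take indices with lines $\ell,\ell'$, and take distinct labels $X(p)=Ap+B$ and $Y(p)=A'p+B'$. If $\ell,\ell'$ are parallel or equal, then the sets meet in the gadget of their class. Otherwise, the lines cross at a point $p_0$. If $X(p_0)\ne Y(p_0)$, then the sets meet in the gadget of $p_0$.

Suppose that $X(p_0)=Y(p_0)$. Then $A\ne A'$, and we pick $l$ with $A_l\ne A'_l$. The three maps
$$\Delta_j(p)=\phi_j(X(p)_l)-\phi_j(Y(p)_l)=\phi_j\big((A_l-A'_l)(p-p_0)\big)$$
vanish on three distinct lines through $p_0$. Choose $j$ so that this line is neither $\ell$ nor $\ell'$. Two affine maps with zero sets $\ell$ and $\ell'$ span all affine maps that vanish at $p_0$, and by the choice of $j$, both coefficients of $\Delta_j$ are nonzero. So we can write $\Delta_j=f-f'$, where $f$ has zero set $\ell$ and $f'$ has zero set $\ell'$.

Put $\vartheta(p)=\phi_j(X(p)_l)-f(p)$. Then $\phi_j(Y(p)_l)-\vartheta(p)=f'(p)$. Thus both sets use the gadget of $(l,j,\vartheta)$ with different labels, and they meet there. □

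**Lemma 9.3.** *For all $c\ge1$ and $\epsilon>0$, and every sufficiently large $D$, there is a gadget with $D$ indices, at least $D^c$ labels, and sets of size at most $(1+\epsilon)D$.*

*Proof.* Fix $J$ with $2^{J+1}\ge c(J+2)$. For a prime $a$, start with the $(a^2,a^2,a^2)$-gadget of Fact 9.1 and apply Lemma 9.2 $J$ times, with $\rho=1,2,\dots,2^{J-1}$. Each application increases the ratio $L/h$ by $16\rho^2/a$. We obtain a gadget with $h=a^{J+2}$ indices, $a^{2^{J+1}}\ge h^c$ labels, and $L\le(1+6\cdot4^J/a)h$. By the prime number theorem, we can choose $a$ with $D\le h\le(1+o(1))D$ as $D\to\infty$. Discard the surplus indices. □

### 9.2. The instance.

The passage from constraints to sets is the standard one, and it preserves Lasserre solutions as in Tulsiani [23].

*Proof of Theorem 8.1.* We may assume that $\epsilon<\frac14$. Let $r=\lceil1/\epsilon\rceil+2$ and $D=\lfloor k/(2+2\epsilon)\rfloor$. Take the system of Proposition 8.2. For large $k$, Lemma 9.3 gives a gadget with $D$ indices, label set $\Sigma$, and sets of size at most $k/2$. Give each vertex $v$ of $H$ its own copy $\Gamma_v$, and index this copy by the edges at $v$.

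For each edge $e=uv$ and each pair of labels $(X,Y)$ that satisfies its constraint, create the set
$$\Gamma_u(e,X)\cup\Gamma_v(e,Y).$$
It has at most $k$ elements. By (ii) and (iii), two of these sets intersect if and only if they give different labels to a common vertex. Hence a packing uses each edge at most once, and it agrees with a single labeling. By Proposition 8.2(1), we have $\mathrm{OPT}<\frac r{r-2}N$.

Let $t=\lfloor\beta N/(40r)\rfloor$. For the set $Z$ created from $e=uv$ and $(X,Y)$, let $\mathbf 1_Z\in\mathcal F_2$ be the indicator of the event that $u$ has label $X$ and $v$ has label $Y$. For a family $I$ of at most $2t$ sets, define
$$y_I=\widetilde{\mathbb E}\Big[\prod_{Z\in I}\mathbf 1_Z\Big].$$
If two sets of $I$ intersect, then the product is the zero function, so $y_I=0$. Products of at most $t$ indicators lie in $\mathcal F_{2t}$, so the moment matrix is positive semidefinite. Also, $y_\emptyset=1$. Thus $y$ is a solution at level $t$.

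The indicators of the sets created from $e$ sum to the indicator of the constraint of $e$. So the value of $y$ is $DN/2$. For large $k$, the ratio of this value to $\mathrm{OPT}$ is at least
$$\Big(1-\frac2r\Big)\frac D2\ \ge\ (1-2\epsilon)\Big(\frac{k}{4+4\epsilon}-\frac12\Big)\ \ge\ \Big(\frac14-\epsilon\Big)k .$$
The number of sets is $n=(DN/2)\,q^{r+1}$. Hence, for large $N$, we have $t\ge\gamma n$ for a constant $\gamma>0$ that depends only on $k$ and $\epsilon$. □

The integrality ratio does not increase with the level. Theorems 6.1 and 8.1 therefore combine as follows.

**Corollary 9.4.** *For every $\epsilon>0$ there is $t_0=O(\epsilon^{-73})$ such that, for all sufficiently large $k$ and all $t\ge t_0$, the integrality ratio of $\mathrm{LAS}_t$ for $k$-Set Packing lies between $(\frac14-\epsilon)k$ and $(\frac14+\epsilon)k$, with or without weights. The same holds on $(k+1)$-claw-free graphs for all $t\ge k$.*

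We have not tried to optimize the exponent 73. We do not know whether one fixed level, independent of $\epsilon$, already has ratio $(\frac14+o(1))k$.
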